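\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Coex}{\mathrm{Coex}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\wT}{\widetilde{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Coexistence of arbitrarily many types]{Coexistence of arbitrarily many types in first-passage percolation models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ infections that spread with the same i.i.d.\ passage times on $\Zd$, $d\ge2$, or on the infinite cluster of Bernoulli percolation. Assuming only that the passage times are not constant and that the time constant is positive, we prove that for every $N$ all the types can grow unboundedly with positive probability. If the support of the passage times contains $0$ or is unbounded, this holds for every set of sources from which $N$ disjoint infinite paths can be drawn; for every other support it fails for some such set. For diffuse passage times, the tree of infection almost surely has infinitely many ends. No moment is required. The key step is that the limit shape has no corner in any dimension. In particular it is never a polytope, and in the plane it is differentiable.
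\end{abstract}

\maketitle

\section{Introduction}

In the multitype version of Richardson's model, $N$ infections start from distinct sources $s_1,\dots,s_N\in\Zd$. They all need the same random time to cross a given edge, and each site keeps the type that reaches it first. There are two possible outcomes:
\begin{itemize}
\item some type is enclosed by the others and conquers only finitely many sites;
\item every type conquers infinitely many sites, which is called \emph{coexistence}.
\end{itemize}
The basic question is for which $N$, and which sources, coexistence has positive probability. A companion question, expected to have the answer ``infinitely many'', asks for the number of ends of the tree formed by the geodesics from one site; see \cite{ADH}.

H\"aggstr\"om and Pemantle \cite{HP} proved that two types can coexist for exponential times on $\Z^2$. Garet and Marchand \cite{GM} and Hoffman \cite{Hof05} extended this to stationary ergodic times in every dimension. Under assumptions on the moments and on the support, \cite{GM} treats every pair of sources and obtains two ends with positive probability. It leaves the case $N\ge3$ open. Hoffman \cite{Hof08} then showed in the plane that there can be as many coexisting types as the limit shape has sides, hence at least four. Ahlberg \cite{Ahl} proved that the two questions are equivalent in the plane.

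To go further along this line, one has to know that the limit shape is not a polytope. This was established for special planar laws by Damron and Hochman \cite{DH} and by Auffinger and Damron \cite{AD}. A recent preprint of OpenAI \cite{OAI} proves that the planar limit shape is differentiable for Gamma laws, which gives every $N$ for these laws on $\Z^2$. Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS} adapted that proof to planar last-passage percolation with general weights under moment conditions, and they expect the same extension in first-passage percolation. We know of no earlier result giving an arbitrary number of types in Richardson's model when $d\ge3$.

The purpose of this paper is to answer both questions for independent passage times, in every dimension and without any moment assumption. The times may be infinite, so the chemical distance in Bernoulli percolation is included. For every non-constant law with a positive time constant, we prove the following.
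\begin{itemize}
\item For every $N$, there are $N$ sources that coexist with positive probability (Theorem~\ref{thm:coex}).
\item Any two sources can coexist. If the support of the law contains $0$ or is unbounded, then $N$ given sources can coexist if and only if $N$ disjoint infinite paths can be drawn from them. This criterion fails for every other support (Theorem~\ref{thm:sources}).
\item If the law has no finite atom, the tree of geodesics from any site of the infinite cluster almost surely has infinitely many ends (Theorem~\ref{thm:ends}).
\end{itemize}
Independence cannot be weakened to the ergodicity assumed in \cite{GM}: Brito and Hoffman \cite{BH} built ergodic planar models with exactly four ends.

The proof is organized as follows. The key step, in Section~3, is that the limit shape has no corner, that is, no point where the normal cone has dimension $d$ (Theorem~\ref{thm:corner}). We follow the plan of the planar proof in \cite{OAI}, and explain there what has to be replaced. In the plane, the result is differentiability for every law. For $d\ge3$ we do not obtain differentiability, since ridges are not excluded, but we do obtain infinitely many tangent hyperplanes.

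In Section~4, each tangent hyperplane provides a direction of escape for one type, and this gives coexistence from distant sources. Section~5 moves the sources to prescribed places by modifying finitely many passage times. Section~6 shows that the resulting geodesics can be reached from a single site. We begin by recalling the shape theorem in the form that we need.

\section{Reminder on the asymptotic shape}

\subsection*{Notation}
Let $d\ge2$. We write $|x|$ for the $\ell^1$ norm, $B(x,r)=\{y\in\Zd:|y-x|\le r\}$, and $[x]$ for a lattice point closest to $x\in\R^d$. Paths are simple nearest-neighbor paths; when we concatenate paths, loops are erased. The last vertex of a finite path $\gamma$ minus its first vertex is denoted by $\Delta\gamma$.

\subsection*{Assumptions}
The passage times $t(e)$ of the edges are independent, with common law $\nu$ on $[0,\infty]$. Let $p_c$ be the threshold of bond percolation on $\Zd$. Throughout the paper we assume
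\begin{equation}\tag{H}\label{H}
\nu(\{0\})<p_c<\nu([0,\infty)),\qquad\text{and $\nu$ is not a Dirac mass.}
\end{equation}
The second inequality gives an infinite cluster $C_\infty$ of edges with finite time. The first one is equivalent to the positivity of the time constant. Exponential laws satisfy \eqref{H}, and so does the law $p\delta_1+(1-p)\delta_\infty$ with $p_c<p<1$, which defines the chemical distance.

\subsection*{The travel time}
Let $t(\gamma)$ be the sum of the times of the edges of $\gamma$, and let $T(x,y)$ be the infimum of $t(\gamma)$ over the paths from $x$ to $y$. A path of finite time that achieves this infimum is a \emph{geodesic}. An infinite path whose finite subpaths are geodesics is a \emph{semi-infinite geodesic}, or \emph{ray} for short.

Fix $M<\infty$ with $\nu([0,M])>p_c$ and call an edge \emph{light} if $t(e)\le M$. Let $\cC$ be the infinite cluster of light edges. Let $\tilde x$ be the point of $\cC$ closest to $x$, with ties broken in a translation invariant way, and set $\wT(x,y)=T(\tilde x,\tilde y)$. Cerf and Th\'eret \cite[Theorems 1--4]{CT} proved that there is a norm $\mu$ on $\R^d$, which does not depend on $M$, such that $\wT(0,nx)/n\to\mu(x)$ in $L^1$ for $x\in\Zd$, and
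\begin{equation}\label{shape}
\wT(0,x)=\mu(x)+o(|x|)\quad\text{a.s., as }|x|\to\infty .
\end{equation}
The norm $\mu$ has the symmetries of the lattice, and its unit ball is the \emph{limit shape}. By subadditivity, $\mu(x)\le\E\wT(0,x)$.

The next lemma collects the percolation estimates that replace moment assumptions.

\begin{lemma}\label{lem:U}
If $M$ is large enough, there are a constant $K\ge1$ and a stationary family $(U(x))_{x\in\Zd}$ of positive random variables with finite moments of all orders, such that for every $r\ge U(x)$:
\begin{itemize}
\item[(a)] $B(x,r)$ meets $\cC$, and every path of finite time that meets $B(x,r)$ and is not contained in $B(x,2r)$ has a vertex in $\cC\cap B(x,2r)$;
\item[(b)] any two vertices of $\cC\cap B(x,2r)$ are joined by a light path with at most $Kr$ edges.
\end{itemize}
\end{lemma}

\begin{proof}
It suffices to show that the probability that (a) or (b) fails for some $r\in[l,l+1]$ decays exponentially in $l$. In supercritical percolation, the probability that $0$ and $y$ are connected but at chemical distance at least $l$ decays exponentially in $l$, uniformly in $|y|\le cl$, for some $c>0$. So does the probability that $B(0,l)$ misses the infinite cluster. (See \cite{AP} and \cite[Theorems 6 and 8]{CT}.) This settles (b) and the first part of (a).

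For the second part, tile $\Zd$ by cubes of side $n$. Call a cube good if the concentric cube of side $3n$ has the following two properties. Its edges of finite time form exactly one cluster of diameter at least $n/2$, and this cluster contains a crossing of each of the $3^d$ subcubes. None of its edges has a time in $(M,\infty)$. Taking $n$ large and then $M$ large makes the probability of being good as close to $1$ as we like \cite{AP}, \cite[Section 7.4]{Gri}. By \cite{LSS}, the good cubes then dominate a site percolation of density close to $1$. By Peierls' argument, the diameters of the components of the complement of its infinite cluster have exponential tails.

The large clusters of adjacent good cubes are light and meet each other, so those attached to the infinite cluster of good cubes lie in $\cC$. Outside an event of exponentially small probability, every path that crosses $B(x,2r)\setminus B(x,r)$ visits such a cube during the crossing. If the path has finite time, the visited vertex belongs to the large cluster of that cube.
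\end{proof}

We fix such an $M$. After enlarging $K$, we have for all $x,x',y,y'\in\Zd$ and $z\in\cC$
\begin{align}
\wT(x,x')&\le T(y,y')+K\big(|x-y|+|x'-y'|+U(x)+U(x')\big),\label{comp}\\
\wT(x,z)&\le T(x,z)+KU(x).\label{comp2}
\end{align}
Indeed, put $r=|x-y|+U(x)$ and $r'=|x'-y'|+U(x')$, and take a path of finite time from $y$ to $y'$. If it lies in $B(x,2r)$ or in $B(x',2r')$, then $|x-x'|\le2(r+r')$ and (b) bounds $\wT(x,x')$. Otherwise it meets $\cC$ in both balls, and (b) joins these vertices to $\tilde x$ and $\tilde x'$. The proof of \eqref{comp2} is the same.

Taking $y=y'=x$ in \eqref{comp} shows that $\wT(0,x)/|x|$ has bounded moments, so \eqref{shape} also holds in $L^2$. By the Borel--Cantelli lemma, $U(x)=o(|x|)$. Hence
\begin{equation}\label{lower}
T(\tilde0,x)\ge\mu(x)-o(|x|)\quad\text{a.s.}
\end{equation}
Similarly, all balls for $T$ are finite. Therefore geodesics exist between vertices at finite distance. Any sequence of geodesics from $y$ to points tending to infinity has a subsequence that converges to a ray from $y$.

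\subsection*{Supporting forms}
For $u\ne0$, let $\partial\mu(u)$ be the compact convex set of linear forms $\ph$ with $\ph\le\mu$ and $\ph(u)=\mu(u)$. Recall that
\begin{equation}\label{deriv}
\lim_{S\to\infty}\big(\mu(Su+v)-S\mu(u)\big)=\max_{\ph\in\partial\mu(u)}\ph(v),
\end{equation}
locally uniformly in $v$. The norm $\mu$ is differentiable at $u$ if and only if $\partial\mu(u)$ has a single element, the \emph{gradient} at $u$. Such points $u$ are dense.

\begin{defi}
A point $u\neq0$ is a \emph{corner} if $\partial\mu(u)$ contains $d$ linearly independent forms.
\end{defi}

\section{Absence of corners}

\begin{theorem}\label{thm:corner}
Under \eqref{H}, the norm $\mu$ has no corner.
\end{theorem}

\begin{coro}\label{cor:shape}
Under \eqref{H}:
\begin{enumerate}
\item the limit shape is not a polytope, and the gradient of $\mu$ takes infinitely many values;
\item $\mu$ is differentiable at $e_1=(1,0,\dots,0)$;
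\item if $d=2$, then $\mu$ is differentiable on $\R^2\setminus\{0\}$.
\end{enumerate}
\end{coro}

\begin{proof}
A vertex of a polytope is a corner. If there were finitely many gradients, $\mu$ would be their maximum and the limit shape would be a polytope. Next, $\partial\mu(e_1)$ is invariant under the signed permutations of the last $d-1$ coordinates, which act irreducibly on $\R^{d-1}$. So its dimension is $0$ or $d-1$, and the second case is a corner. Finally, two distinct elements of $\partial\mu(u)$ are always linearly independent.
\end{proof}

Here is the idea of the proof. At a corner $u$, a sideways move has a cost proportional to its size. A path in a tube of direction $u$ is unlikely to beat a supporting form by a fixed fraction of the width of the tube, because one could then beat $\mu$ by choosing among parallel tubes. On the other hand, staying in a tube for long enough has a definite cost. A path thus pays whether it moves sideways or not, which contradicts \eqref{shape}.

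This plan, with its parallel trials, its characteristic length and its final use of the van den Berg--Kesten inequality, is that of \cite{OAI}. There and in \cite{JRS}, a change of measure gives a polynomial bound on the characteristic length, and nested grids then handle paths with arbitrary endpoints. We replace both steps by an exploration argument (Lemmas~\ref{lem:extend} and~\ref{lem:gain}) that works however large the length is. This is what removes the assumptions on $\nu$. We also use $d$ supporting forms in place of a transverse coordinate, and a computation of expectations in place of oriented percolation.

\subsection*{Setting of the proof}
Suppose that $u$ is a corner, with $\mu(u)=1$. Choose linearly independent extreme points $\ph_1,\dots,\ph_d$ of $\partial\mu(u)$, and put
\[
\|x\|=\max_k\ph_k(x)-\min_k\ph_k(x),\qquad V(a)=\{x\in\Zd:\|x\|\le a\}.
\]
Then $\|\cdot\|$ is a seminorm with kernel $\R u$, so $V(a)$ is a tube of direction $u$. The \emph{excess} of a path is
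\[
X_k(\gamma)=t(\gamma)-\ph_k(\Delta\gamma).
\]
It is additive along a path, and nonnegative when $\ph_k(\Delta\gamma)\le0$.

In this section, $C,C',C_0,C_1,\dots$ and $O(1)$ denote quantities bounded in terms of $\nu$, $d$, $u$ and the $\ph_k$ only. Two parameters $A\ge1$ and $\delta\in(0,1)$ will be fixed at the end. The scale $r$ is an integer, taken large after all other choices.

\begin{lemma}\label{lem:trials}
Let $C_0=2K+1$, $A\ge1$ and $q>0$. If $r$ is large, then for all $k$ and all $z\in\Zd$, the probability that $V(Ar)$ contains a path from $B(0,r)$ to $B(z,r)$ of time at most $\ph_k(z)-C_0r$ is less than $q$.
\end{lemma}

\begin{proof}
Write $\ph=\ph_k$. Suppose that for arbitrarily large $r$ there is a $z$ for which this event has probability at least $q$. Since $\ph$ lies on the relative boundary of $\partial\mu(u)$, there is $v\notin\R u$ for which the maximum in \eqref{deriv} is attained at $\ph$. We normalize it by $\|v\|=3A$. For an integer $n$ and a number $S>0$, set
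\[
g(j)=\mu(Su+jv)+\mu\big(Su+(n-j)v\big)-2S-n\ph(v).
\]
For $j>n$, the triangle inequality gives $g(j)\le2j\mu(v)$. Choose $n$ such that $\sum_{j>n}2j\mu(v)(1-q)^j\le1/4$. Then, by \eqref{deriv}, choose $S$ such that $g(j)\le1/4$ for $0\le j\le n$.

Let $x_j=[r(Su+jv)]$ for $j\ge0$, and $w=z+[r(2Su+nv)]$. The tubes $x_j+V(Ar)$ are disjoint, so the translates of our event by the $x_j$ are independent. The index $J$ of the first one that occurs satisfies $\P(J\ge j)\le(1-q)^j$. Hence $\E g(J)\le1/2$. By \eqref{comp},
\[
\wT(0,w)\le\wT(0,x_J)+\ph(z)-r+K\big(U(x_J)+U(x_J+z)\big)+\wT(x_J+z,w).
\]
By the Cauchy--Schwarz inequality, $\E U(x_J)$ and $\E U(x_J+z)$ are bounded uniformly in $r$ and $z$, and
\[
\E\big|\wT(0,x_J)-r\mu(Su+Jv)\big|\le\sum_{j\ge0}(1-q)^{j/2}\big\|\wT(0,x_j)-r\mu(Su+jv)\big\|_{L^2}=o(r).
\]
Here we used \eqref{shape} in $L^2$ and dominated convergence. In the same way, $\wT(x_J+z,w)$ is within $o(r)$ of $r\mu(Su+(n-J)v)$ in $L^1$, uniformly in $z$ by stationarity. Therefore
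\[
\E\wT(0,w)\le\ph(w)+r\,\E g(J)-r+o(r)\le\ph(w)-r/2+o(r).
\]
This contradicts $\ph(w)\le\mu(w)\le\E\wT(0,w)$.
\end{proof}

Consider the slabs $\Sigma_k(h)=V(3Ar)\cap\{0\le\ph_k\le h\}$ and the event
\[
D_k(h)=\{\Sigma_k(h)\text{ contains a path }\gamma\text{ with }\ph_k(\Delta\gamma)\ge h-r\text{ and }X_k(\gamma)\le r\}.
\]
Say that $L$ is \emph{$k$-short} if $\P(D_k(h))\ge\delta$ for every integer $h\in[r,L)$. Over a short length, a path can be prolonged cheaply from a given vertex, using only the edges ahead of it.

\begin{lemma}\label{lem:extend}
There is a constant $C_2$ with the following property. Given $A$ and $\delta$, there are $A'$ and $q>0$ such that, if $r$ is large, $L$ is $k$-short and $0\le s\le L$, then with probability at least $q$ there is a path from $0$ to $\{\ph_k\ge s-C_2r\}$, of time at most $s$, whose vertices other than $0$ lie in $V(A'r)\cap\{0<\ph_k\le s\}$.
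\end{lemma}

Such a path has $X_k\le C_2r$. By the symmetry $x\mapsto-x$, the lemma also provides paths going backwards.

\begin{proof}
Write $\ph=\ph_k$ and take a unit lattice vector $\xi$ with $\ph(\xi)>0$. Fix $\theta$, the inverse of a large integer, such that
\[
B(n\xi,(K+2)\theta n)\subset\{\ph\ge2\theta n\}\qquad\text{for all }n\ge1.
\]
Put $x=(r/\theta)\xi$. Then $|x|>2r$ and $\ph(x)\ge2r$.

We first connect $0$ to $B(x,r)$. Choose $n_0\ge4/\theta$ such that, with probability at least $1/2$, we have $U(n\xi)\le\theta n$ for all $n\ge n_0$. On this event, let $n_0\le n\le n'\le(1+\theta/2)n$. The points of $\cC$ closest to $n\xi$ and $n'\xi$ lie in $B(n\xi,2\theta n)$. By Lemma~\ref{lem:U}(b), they are joined by a light path with at most $K\theta n$ edges, and this path stays in $\{\ph>0\}$. Chaining such paths along a geometric progression, we get a light path in $\{\ph>0\}$ from $B(n_0\xi,\theta n_0)$ to $B(x,r)$ with at most $Cr$ edges. The existence of such a path is a decreasing event. So is the event that all edges of $[0,n_0\xi]$ and of $B(n_0\xi,\theta n_0)$ are light. By Harris' inequality, the following decreasing event has probability bounded below independently of $r$:
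\begin{itemize}
\item[$E_1$:] there is a light path from $0$ to $B(x,r)$ with at most $Cr$ edges, whose vertices other than $0$ lie in $\{\ph>0\}$.
\end{itemize}

Next, let $h\in[C'r,L)$ be an integer, where $C'$ is a large constant. A path realizing $D_k(h)$ starts in $\Sigma_k(r)$. This set is covered by a number $n(A)$ of balls $B(y,r)$ with $y\in\Sigma_k(r)$. For one of these balls, such a path starts in it with probability at least $\delta/n(A)$. Translating by $x-y$, we see that the following decreasing event has probability at least $\delta/n(A)$:
\begin{itemize}
\item[$E_2$:] there is a path in $V((6A+C)r)\cap\{\ph>0\}$ from $B(x,r)$ to $\{\ph\ge h\}$ of time at most $h+r$.
\end{itemize}

By Harris' inequality again, and since $\P(U(x)>r)\to0$, the event $E_1\cap E_2\cap\{U(x)\le r\}$ has probability at least some $q(A,\delta)>0$. On this event both paths meet $B(x,r)$, and neither is contained in $B(x,2r)$. By Lemma~\ref{lem:U} they are joined by a light path with at most $Kr$ edges, lying in $B(x,(K+2)r)\subset\{\ph>0\}$. If $C'$ is large enough, we obtain a path from $0$ to $\{\ph\ge h\}$ of time at most $h+C'r$, whose other vertices lie in $V(A'r)\cap\{\ph>0\}$.

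Set $C_2=2C'+1$. If $s\le C_2r$, the trivial path is suitable. Otherwise take $h=\lfloor s-C'r\rfloor$ and stop the above path when it first enters $\{\ph\ge s-C_2r\}$.
\end{proof}

We can now free the endpoints in Lemma~\ref{lem:trials}. Put $C_1=C_0+2C_2+2\mu(e_1)$ and
\[
G_k(h)=\{\Sigma_k(h)\text{ contains a path }\gamma\text{ with }X_k(\gamma)\le-C_1r\}.
\]
It is essential that $C_1$ depends neither on $A$ nor on $\delta$.

\begin{lemma}\label{lem:gain}
Given $A$ and $\delta$, if $r$ is large, then $\P(G_k(L))<\delta/2$ for every $k$ and every $k$-short $L$.
\end{lemma}

\begin{proof}
Write $\ph=\ph_k$, $X=X_k$, and suppose that $\P(G_k(L))\ge\delta/2$. Stopping a path at a vertex where $\ph$ is maximal does not increase $X$. So on $G_k(L)$ there is a vertex $z$ which ends a path in $\Sigma_k(L)\cap\{\ph\le\ph(z)\}$ with $X\le-C_1r$. List the vertices by increasing values of $\ph$, and take the first such $z$.

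The event $\{z=z_0\}$ depends only on the edges with both ends in $\{\ph\le\ph(z_0)\}$. The prolongation from $z_0$ given by Lemma~\ref{lem:extend}, with $s=L-\ph(z_0)$, depends only on the other edges. Hence, with probability at least $q\delta/2$, the set
\[
W=V((3A+A')r)\cap\{0\le\ph\le L\}
\]
contains a path that ends in $\{\ph\ge L-C_2r\}$ and has $X\le-(C_1-C_2)r$.

We repeat this at the other end. Starting such a path at a vertex where $\ph$ is minimal does not increase $X$. List the vertices by decreasing values of $\ph$. Take the first $z'$ from which such a path starts and stays in $W\cap\{\ph\ge\ph(z')\}$, and prolong it backwards with $s=\ph(z')$. With probability at least $q^2\delta/2$, we get a path in $V((3A+2A')r)$ from $\{0\le\ph\le C_2r\}$ to $\{L-C_2r\le\ph\le L\}$ with $X\le-(C_1-2C_2)r$.

The two end regions are covered by balls of radius $r$ centered in them, whose number is bounded independently of $r$ and $L$. So there are deterministic $y,y'$ such that, with probability bounded below in terms of $A$ and $\delta$, the tube contains a path from $B(y,r)$ to $B(y',r)$ of time at most
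\[
\ph(y'-y)+2\mu(e_1)r-(C_1-2C_2)r=\ph(y'-y)-C_0r.
\]
After translation by $-y$, this contradicts Lemma~\ref{lem:trials} for a tube of radius $(6A+4A')r$.
\end{proof}

From now on, $L$ is the smallest integer $h\ge r$ such that $\P(D_k(h))<\delta$ for some $k$. It is $k$-short for every $k$.

We shall use the following way of \emph{cutting} a path. Suppose that $\ph_k(\Delta\gamma)>0$, and let $I_1,I_2,\dots$ be disjoint intervals lying between the values of $\ph_k$ at the two ends of $\gamma$. Since $\ph_k$ varies by $O(1)$ along an edge, $\gamma$ has disjoint subpaths $\gamma_j\subset\{\ph_k\in I_j\}$ with $\ph_k(\Delta\gamma_j)\ge|I_j|-O(1)$. Intervals of length $O(1)$ are disregarded.

\begin{lemma}\label{lem:L}
Given $A$ and $\delta$, if $r$ is large, then $3Ar\le L<\infty$.
\end{lemma}

\begin{proof}
Let $r\le h\le3Ar$, $y=[ru/4]$ and $y'=[(h-r/4)u]$. Every vertex $x\notin\Sigma_k(h)$ satisfies
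\[
\mu(x-y)+\mu(y'-x)\ge h-O(1).
\]
This follows from $\mu\ge|\ph_k|$ if $\ph_k(x)\notin[0,h]$, and from $\mu\ge\max_j\ph_j$ if $\|x\|>3Ar$. On the other hand, $\wT(y,y')=h-r/2+o(r)$ in probability. Apply \eqref{lower} around $y$ and around $y'$. With probability tending to $1$, uniformly in $h$, the geodesic from $\tilde y$ to $\tilde y'$ stays in $\Sigma_k(h)$ and realizes $D_k(h)$. Thus $L\ge3Ar$.

Suppose that $L=\infty$. Then $\P(G_1(h))<\delta/2$ for all $h$, by Lemma~\ref{lem:gain}. There is $b<\infty$ with $\nu([b,\infty])>0$ and $b|u|>1$. This is clear if $\nu$ has unbounded support. Otherwise it follows from $1=\mu(u)\le|u|\,\E t(e)$, because $\nu$ is not a Dirac mass.

Call $V(3Ar)\cap\{s\le\ph_1\le s+S\}$ a \emph{wall} if all its edges have time at least $b$. A path $\gamma$ in a wall has $|\Delta\gamma|\ge\ph_1(\Delta\gamma)|u|-CAr$. So, if $\ph_1(\Delta\gamma)\ge S-O(1)$, then
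\[
X_1(\gamma)\ge(b|u|-1)(S-O(1))-CbAr>(2C_1+1)r,
\]
provided that $S$ is large enough in terms of $r$. Keep $r$ and $S$ fixed and let $h\to\infty$. By independence, with probability tending to $1$ there is a wall with $[s,s+S]\subset(r,h-r)$. A path realizing $D_1(h)$ has a subpath that crosses this wall, and then one of the two remaining parts realizes $G_1(h)$. Hence $\P(D_1(h))\le\delta/2+o(1)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corner}]
Fix, in this order,
\[
m=\lceil2C_1\rceil+4,\quad C_3=(2m+7)(C_1+1),\quad\eta=\frac1{C_3+2},\quad A=\frac{d(C_3+1)}{\eta}.
\]
We choose $\delta$ below, and then $r$ large. After renumbering the forms, Lemmas~\ref{lem:gain} and~\ref{lem:L} give $3Ar\le L<\infty$ and
\begin{equation}\label{rare}
\P(D_1(L))<\delta,\qquad\P(G_k(L))<\delta\quad(1\le k\le d).
\end{equation}
Let $\psi=(1-\eta)\ph_1+\frac\eta d\sum_k\ph_k$ and $X(\gamma)=t(\gamma)-\psi(\Delta\gamma)$. Then $\psi(u)=1$, and
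\begin{equation}\label{gap}
\max_k\ph_k(x)-\psi(x)\ge\frac\eta d\|x\|\qquad(x\in\R^d).
\end{equation}

\smallskip\noindent\emph{Step 1: pieces, cells and witnesses.}
A \emph{piece} is a path stopped the first time its displacement $\Delta$ satisfies $\|\Delta\|\ge Ar$ or $|\ph_1(\Delta)|\ge mL$. Take a lattice $\Gamma$ in $\ker\ph_1$ such that every point of $\ker\ph_1$ is within $\|\cdot\|$-distance $1/2$ of $\Gamma$. The \emph{cells} are the points $[iLu+ry]$ with $i\in\Z$ and $y\in\Gamma$. Assign to each vertex $x$ a cell $c$ with $\|x-c\|\le r$ and $|\ph_1(x-c)|\le L$.

If a piece starts at a vertex with cell $c$, all its vertices $y$ satisfy
\begin{equation}\label{box}
\|y-c\|\le2Ar+O(1),\qquad|\ph_k(y-c)|\le(m+3)L\quad(1\le k\le d).
\end{equation}
The cell of its last vertex takes at most $N_0$ values, where $N_0$ does not depend on $\delta$, $r$ or $L$.

A \emph{witness} for $c$ is a path that realizes the translate of one of the events in \eqref{rare} by one of the vectors $c+[jLu]$, $|j|\le m+3$. The existence of a witness for $c$ is a decreasing event that depends on finitely many edges. Its probability is at most $\delta'=(2m+7)(d+1)\delta$.

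\smallskip\noindent\emph{Step 2: a piece without witnesses has $X\ge r$.}
Let $\gamma$ be a subpath of a piece with cell $c$, and suppose that $\gamma$ contains no witness for $c$. We claim that
\begin{equation}\label{nogain}
X_k(\gamma)\ge-C_3r\qquad(1\le k\le d).
\end{equation}
This is trivial if $\ph_k(\Delta\gamma)\le0$. Otherwise cut $\gamma$ along the $\ph_k$-ranges of the $2m+7$ translates of $\Sigma_k(L)$, shortened by $O(1)$ so as to be disjoint. By \eqref{box}, each resulting subpath lies in the corresponding slab, so it has $X_k>-C_1r$. The discarded parts have nonnegative time, and the sum of their $\ph_k$-increments is $O(1)$. This proves \eqref{nogain}.

Now let $\gamma$ be a whole piece without witnesses. If $\|\Delta\gamma\|\ge Ar$, then \eqref{gap} and \eqref{nogain} give
\[
X(\gamma)\ge-C_3r+\eta Ar/d=r.
\]
If $\ph_1(\Delta\gamma)\le-mL$, then $X_1(\gamma)\ge mL\ge2r$. If $\ph_1(\Delta\gamma)\ge mL$, cut $\gamma$ as above with $k=1$. At least $m-1$ subpaths cross a whole slab. They have $X_1>r$, since they do not realize a translate of $D_1(L)$. At most two others are incomplete, so
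\[
X_1(\gamma)\ge(m-1)r-2C_1r-O(1)\ge2r.
\]
In these last two cases, $X(\gamma)\ge2(1-\eta)r-\eta C_3r=r$.

\smallskip\noindent\emph{Step 3: general pieces.}
Go along a piece, and make a cut each time the current segment first contains a witness. This gives some number $j\ge0$ of segments with edge-disjoint witnesses, and a last segment with none. Each of the first $j$ segments has no witness once its last edge is removed. So \eqref{nogain} gives $X\ge-(j+1)(C_3+1)r$. This bound also holds for an initial part of a piece. Together with Step~2, it shows that every piece has
\[
X\ge r-C_4\,jr,\qquad\text{where }C_4=2C_3+3.
\]

\smallskip\noindent\emph{Step 4: counting.}
Divide a path starting from a given vertex $x_0$ into $n$ successive pieces and a remainder. Let $c_0,\dots,c_n$ be the cells of their first vertices, and let $j_0,\dots,j_n$ be the numbers of witnesses found in Step~3. Then
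\[
X\ge nr-C_4r\Big(1+\sum_ij_i\Big).
\]
Put $\ell=\lceil n/(2C_4)\rceil$. There are at most $N_0^n$ sequences of cells, and at most $2^{n+\ell}$ ways of distributing $\ell$ witnesses among them. The van den Berg--Kesten inequality \cite{BK} (see \cite{AGH} for general product spaces) bounds the probability that decreasing events are realized on disjoint sets of edges by the product of their probabilities. So the probability that some path from $x_0$ with $n$ pieces has $\sum_ij_i\ge\ell$ is at most $(2N_0)^n(2\delta')^\ell$. We choose $\delta$ so small that this is summable in $n$.

Almost surely, for every $x_0$, all paths from $x_0$ with a large enough number $n$ of pieces thus satisfy $X\ge nr/2-C_4r$. Apply this to a geodesic from $\tilde0$ to the point of $\cC$ closest to $[su]$, with $r$ and $L$ fixed and $s\to\infty$. It has at least $s/(2mL)$ pieces, so its excess $X$ grows linearly in $s$. But $\psi(u)=\mu(u)$, so \eqref{shape} says that this excess is $o(s)$. This contradiction ends the proof.
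\end{proof}

\section{Coexistence result}

\begin{defi}
For distinct sources $s_1,\dots,s_N\in\Zd$, the territory of type $i$ is
\[
A_i=\{z\in\Zd:\ T(s_i,z)<T(s_j,z)\text{ for all }j\ne i\}.
\]
The event $\Coex(s_1,\dots,s_N)$ occurs if all the $A_i$ are infinite.
\end{defi}

The territories are disjoint. By the triangle inequality, a geodesic from $s_i$ to a point of $A_i$ stays in $A_i$.

\begin{theorem}\label{thm:coex}
Assume \eqref{H}. For all $N\ge2$ and $\eta>0$, there are sources $s_1,\dots,s_N$ such that
\[
\P\big(\Coex(s_1,\dots,s_N)\ \big|\ s_1,\dots,s_N\in C_\infty\big)\ge1-\eta .
\]
Almost surely, for every $N$ there exist $N$ pairwise disjoint rays.
\end{theorem}

The passage from tangent hyperplanes to coexistence is Hoffman's idea \cite{Hof08}, and the telescoping average below goes back to \cite{GM,Hof05}. We need a version without moments, in which one source is compared with all the points of a large ball.

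\begin{prop}\label{prop:ray}
Let $\mu$ be differentiable at $v$ with gradient $\ph$, and let $\eps>0$. For all large $R$, the following holds with probability at least $1-\eps$. From every $y\in C_\infty$ with $\mu(y)\le2R$ there starts a ray $\gamma$ such that
\[
T(x,w)\ge T(y,w)+\ph(y-x)-\eps R-T(y,\tilde y)
\]
for all $w\in\gamma$ and all $x\in\Zd$ with $\mu(x)\le2R$.
\end{prop}

\begin{proof}
We may assume that $\mu(v)=1$. Let $\delta=\eps/7$. By \eqref{deriv}, there is $S>0$ such that $\mu(Sv+x)\le S+\ph(x)+\delta$ whenever $\mu(x)\le2$. Put $a=[SRv]$ and
\[
Y_k=\wT(-a,a)+\wT(a,ka)-\wT(-a,ka)\ge0 .
\]
By stationarity,
\[
\E Y_k=\E\wT(0,2a)+\E\wT(0,(k-1)a)-\E\wT(0,(k+1)a).
\]
The Ces\`aro means of this sequence converge to $\E\wT(0,2a)-2\mu(a)$, which is $o(R)$. By Fatou's lemma, $\E\liminf_kY_k=o(R)$. Using also \eqref{shape}, we see that the following hold with probability tending to $1$ as $R\to\infty$:
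\begin{itemize}
\item $Y_k\le\delta R$ for infinitely many $k$;
\item $\wT(-a,a)\ge(2S-\delta)R$;
\item $\wT(\pm a,x)\le(S+2\delta)R\mp\ph(x)$ and $KU(x)\le\delta R$ whenever $\mu(x)\le2R$.
\end{itemize}
Take such a $k$, and let $z$ be the point of $\cC$ closest to $ka$. For $\mu(x)\le2R$, the triangle inequality gives
\begin{align*}
\wT(x,z)&\le\wT(a,z)+(S+2\delta)R-\ph(x),\\
\wT(x,z)&\ge\wT(-a,z)-\wT(-a,x)\ge\wT(a,z)+(S-4\delta)R-\ph(x).
\end{align*}
Apply the second bound to $x$ and the first to $y$. With \eqref{comp2}, we get
\[
T(x,z)-T(y,z)\ge\ph(y-x)-7\delta R-T(y,\tilde y).
\]
If $w$ lies on a geodesic from $y$ to $z$, then $T(x,w)-T(y,w)\ge T(x,z)-T(y,z)$. It remains to let $\gamma$ be a subsequential limit of these geodesics as $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coex}]
By Corollary~\ref{cor:shape}, there are points of differentiability $v_1,\dots,v_N$, with $\mu(v_i)=1$, whose gradients $\ph_1,\dots,\ph_N$ are distinct. For $i\neq j$ we have $\ph_i\notin\partial\mu(v_j)$. So there is $c\in(0,1/4)$ with
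\begin{equation}\label{sep}
\ph_i(v_i)=1,\qquad\ph_i(v_j)\le1-3c\quad(i\ne j).
\end{equation}
Let $\eps<c/4$ and let $R$ be large. With probability at least $1-N\eps$, the conclusion of Proposition~\ref{prop:ray} holds for all the $v_i$. On this event, take any points $y_1,\dots,y_N$ with
\begin{equation}\label{near}
y_i\in C_\infty,\qquad\mu(y_i-Rv_i)\le\eps R,\qquad T(y_i,\tilde y_i)\le\eps R .
\end{equation}
Let $\gamma_i$ be the ray from $y_i$ associated with $v_i$. For $w\in\gamma_i$ and $j\ne i$,
\[
T(y_j,w)-T(y_i,w)\ge(3c-4\eps)R>0 .
\]
Thus the rays $\gamma_i$ are pairwise disjoint, and $\Coex(y_1,\dots,y_N)$ occurs.

Take $s_i=[Rv_i]$. By stationarity, $\P(s_i\in C_\infty,\ T(s_i,\tilde s_i)>\eps R)\to0$ as $R\to\infty$. By Harris' inequality, all the $s_i$ lie in $C_\infty$ with probability at least $\P(0\in C_\infty)^N$. The first assertion follows by taking $\eps$ small. The existence of $N$ disjoint rays is a translation invariant event of positive probability, so it is almost sure.
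\end{proof}

\section{Mutual unbounded growth from prescribed sources}

Call distinct sources $s_1,\dots,s_N$ \emph{admissible} if there are $N$ pairwise disjoint infinite paths starting from them. Since each territory is connected and contains its source when it is nonempty, only admissible sources can coexist. This necessary condition was pointed out in \cite{GM}. Below, a law with an atom at $\infty$ counts as having unbounded support.

\begin{theorem}\label{thm:sources}
Assume \eqref{H}.
\begin{enumerate}
\item For any two distinct sources, $\P(\Coex(s_1,s_2))>0$.
\item Suppose that $\supp\nu$ contains $0$ or is unbounded. Then for every $N\ge2$ and all distinct sources,
\[
\P(\Coex(s_1,\dots,s_N))>0\iff s_1,\dots,s_N\text{ are admissible}.
\]
\item If $\supp\nu\subset[a,b]$ with $0<a<b<\infty$, there are admissible sources for which coexistence is impossible.
\end{enumerate}
\end{theorem}

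\subsection*{Examples}
Part (2) applies in every dimension to Richardson's model, to uniform times on $[0,1]$, and to the chemical distance for every $p\in(p_c,1)$. In each of these models, any finite set of sources on a line parallel to an axis can coexist.

\subsection*{Remarks}
1. In the setting of (3), Theorem~\ref{thm:coex} still gives coexisting sources for every $N$. We do not characterize them when $N\ge3$.

2. Moving the sources by a local modification is the method of \cite{GM} and \cite{DeH}. The advantage of order $R$ given by Proposition~\ref{prop:ray} means that arrival times need only be adjusted roughly.

3. We use the following form of finite energy. Take an event of positive probability and a finite set of edges, and resample their times in given sets of positive $\nu$-measure. The law of the new configuration, restricted to that event, is absolutely continuous with respect to $\P$. So any property that the new configuration almost surely has is of positive probability. We write $T'$ for the new travel times.

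\begin{proof}[Proof of (2)]
Let the sources be admissible, and let $v_i$, $\ph_i$ and $c$ be as in \eqref{sep}. We build isolated lanes that lead the sources to the points $x_i=[Rv_i]$ at nearly the same time. Here $O(\cdot)$ is uniform in $R$ and $\eps$.

\smallskip\noindent\emph{Step 1: the lanes.}
Let $\Lambda_i$ be an infinite lattice path from $0$ with monotone coordinates, at bounded distance from the half-line $\R_+v_i$. Take $n$ so large that $[-n,n]^d$ contains the sources and the $\Lambda_i$ are disjoint outside this cube. Let $a_i$ be the last vertex of $\Lambda_i$ in $H=[-n-N,n+N]^d$.

A set of fewer than $N$ vertices misses one of the disjoint infinite paths from the sources. It also misses one of the sets $\Lambda_i\setminus[-n,n]^d$, and one of the connected sets $\{\|x\|_\infty=n+l\}$, $1\le l\le N$. So it does not separate the sources from $\{a_1,\dots,a_N\}$ in $H$. By Menger's theorem, after renumbering the sources, there are disjoint paths in $H$ from $s_i$ to $a_i$.

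Modify each segment $[0,v_i]$ by inserting zigzags in a small ball around $v_i/4$, so as to get simple polygonal arcs $\Gamma_i$ with a common $\ell^1$-length $\lambda$. We take the balls disjoint from each other and from the other segments, and contained in $\{\mu<1/2\}$. Then $\ph_i\le1-2c$ on $\Gamma_j$ for $j\ne i$. For large $R$, continue the path from $s_i$ to $a_i$ along $\Lambda_i$ and then along $R\Gamma_i$. This gives disjoint lattice paths $Q_i$ from $s_i$ to $x_i$, at distance $O(1)$ from $R\Gamma_i$, with $\lambda R+O(1)$ edges.

\smallskip\noindent\emph{Step 2: the rays.}
By Harris' inequality, all the $x_i$ lie in $\cC$ with probability at least $\P(0\in\cC)^N$. Take $\eps<c/4$ small and $R$ large. By Proposition~\ref{prop:ray}, with positive probability there are rays $\gamma_i$ from $x_i$ such that
\[
T(x,w)\ge T(x_i,w)+(1-2\eps)R-\ph_i(x)\qquad(w\in\gamma_i,\ \mu(x)\le2R).
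\]
Taking $x=w$ shows that $\gamma_i$ does not meet $Q_j$ for $j\neq i$, and that it meets $Q_i$ only within its last $O(\eps R)$ steps. Moreover,
\begin{equation}\label{margin}
T(x,w)\ge T(x_i,w)+cR\quad\text{if $w\in\gamma_i$ and $x$ is within distance $1$ of $Q_j$, $j\ne i$.}
\end{equation}
Let $w_i$ be the first vertex of $Q_i$ that lies on $\gamma_i$. The \emph{lane} $P_i$ is the part of $Q_i$ up to $w_i$; it has $\lambda R+O(\eps R)$ edges. Let $f_i$ be the edge by which $\gamma_i$ leaves $w_i$. After $w_i$, the ray $\gamma_i$ meets no lane. Passing to a smaller event of positive probability, we may assume that the $w_i$ and $f_i$ are deterministic.

\smallskip\noindent\emph{Step 3: the modification.}
Call \emph{fence} any edge that has an endpoint in a lane and is neither an edge of a lane nor one of the $f_i$. Fix a finite $\beta\in\supp\nu$, with $\beta=0$ if $0\in\supp\nu$. Resample the edges of the lanes in a short interval $I$ around $\beta$, and let $\tau_i$ be the new time of $P_i$. If $\eps$ and $I$ are small enough, then
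\[
|\tau_i-\tau_j|<cR\qquad\text{for all }i,j.
\]
We can also find $M'$ with $\nu([M',\infty])>0$ that exceeds all the possible values of the $\tau_i$. This is clear if the support is unbounded. If $\beta=0$, choose $M'>0$ first and then $I$. Resample the fences in $[M',\infty]$.

Let $w$ be a vertex of $\gamma_i$ after $w_i$, so that $T'(s_i,w)\le\tau_i+T(x_i,w)<\infty$. Let $j\ne i$. We show that $T'(s_j,w)>T'(s_i,w)$. We may assume that there is a new geodesic $\pi$ from $s_j$ to $w$. Let $x$ be its last vertex in a lane, and $x'$ the next vertex. Note that a path from $s_j$ which uses no fence can leave $P_j$ only by following it to the end and crossing $f_j$. If it later enters a lane $P_k$, it does so through $f_k$ and cannot leave $P_k$ again.

Suppose that $x\in P_i$. If $\pi$ uses a fence before $x$, it reaches $x$ at a time at least $M'>\tau_i$. If it does not, then by \eqref{margin} it reaches $x$ at a time at least $\tau_j+T(w_j,w_i)\ge\tau_j+cR>\tau_i$. Since $T'(s_i,x)\le\tau_i$, type $i$ is strictly faster at $x$, and hence at $w$.

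Suppose that $x\in P_k$ with $k\ne i$. Before $x'$, the path $\pi$ uses a fence or all of $P_j$, so it reaches $x'$ at a time at least $\tau_j$. After $x'$ it uses only unchanged edges. By \eqref{margin},
\[
T'(s_j,w)\ge\tau_j+T(x_i,w)+cR>T'(s_i,w).
\]
So every territory is infinite in the new configuration.
\end{proof}

\begin{proof}[Proof of (1)]
Two distinct sources are always admissible. By (2), we may therefore assume that $\nu$ has bounded support and that $a=\min\supp\nu>0$. We may also take $M$ so large that all edges are light. Then $\mu\ge a|\cdot|$. If we had $\mu(e_1)=a$, all the forms $x\mapsto a(x_1\pm x_2\pm\dots\pm x_d)$ would belong to $\partial\mu(e_1)$, contrary to Corollary~\ref{cor:shape}. Thus $\mu(e_1)>a$. By symmetry, the gradient at $e_1$ is $x\mapsto\mu(e_1)x_1$.

We may assume that $(s_2-s_1)\cdot e_1\ge1$. Let $n=\lfloor R/\mu(e_1)\rfloor$. Let $P_1$ be the segment from $s_1$ to $y_1=s_1-ne_1$, and $P_2$ the segment from $s_2$ to $y_2=s_2+ne_1$. Take $\eps$ small and $R$ large, so that $\eps R+a<(\mu(e_1)-a)n$. With positive probability, Proposition~\ref{prop:ray} gives rays $\gamma_1$ from $y_1$ and $\gamma_2$ from $y_2$, associated with $-e_1$ and $e_1$. Let $0<\delta<a/n$. Resample in $[a,a+\delta]$ those edges of $P_1\cup P_2$ whose time exceeds $a+\delta$. No time increases.

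Let $w\in\gamma_2\setminus(P_1\cup P_2)$, and let $x$ be the last vertex in $P_1\cup P_2$ of a new geodesic from $s_1$ to $w$. If $x=s_2+le_1$ lies in $P_2$, then
\[
T'(s_1,x)\ge a(l+1)>(a+\delta)l\ge T'(s_2,x),
\]
so $w\in A_2$. If $x\in P_1$, then
\[
T'(s_1,w)\ge T(x,w)\ge T(y_2,w)+\mu(e_1)n-\eps R>T(y_2,w)+(a+\delta)n\ge T'(s_2,w).
\]
Hence $A_2$ is infinite, and so is $A_1$ by symmetry.
\end{proof}

\begin{proof}[Proof of (3)]
Let $n>b/a$. Take as sources the origin and all the vertices of $\{\|x\|_\infty=n\}$ except $ne_1$. They are admissible: follow the positive first axis from the origin, and an outward normal to the cube from each other source. If the territory of the origin were infinite, it would contain $ne_1$, since it is connected and contains no other source. But $T(0,ne_1)\ge an>b$, while a neighboring source reaches $ne_1$ in time at most $b$.
\end{proof}

\section{Existence of infinitely many geodesics for diffuse passage times}

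In this section we also assume that $\nu$ has no atom in $[0,\infty)$. Geodesics are then almost surely unique. Those starting from $x\in C_\infty$ form a spanning tree of $C_\infty$, the tree of infection, whose ends are the rays from $x$.

\begin{theorem}\label{thm:ends}
Assume \eqref{H} and that $\nu$ has no atom in $[0,\infty)$. Almost surely, for every $x\in C_\infty$, the tree of infection rooted at $x$ has infinitely many ends.
\end{theorem}

Theorem~\ref{thm:coex} provides disjoint rays with different starting points, and we must attach them to one site. Two rays \emph{coalesce} if they coincide after finite initial parts are removed. Nakajima \cite{Nak} proved, under further assumptions on $\nu$, that the number of rays from a site is almost surely constant. The next lemma is in the same spirit and needs no moment.

\begin{lemma}\label{lem:attract}
Almost surely, for all $x,y\in C_\infty$, if only finitely many rays start from $y$, then each of them coalesces with a ray from $x$.
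\end{lemma}

\begin{proof}
Fix $x$, $y$ and an integer $m$. Let $E$ be the event that $x,y\in C_\infty$, that at most $m$ rays start from $y$, that they are distinguished by their first $m$ steps, and that one of them coalesces with no ray from $x$. Let $\gamma=(\gamma_n)_{n\ge0}$ be the first such ray in a fixed lexicographic order. It suffices to show that $\P(E)=0$. We shall see that lowering one distant edge of $\gamma$ creates a very late coalescence, which is a rare event.

For $R>m$, let $F_R$ be the event that some ray $\sigma$ from $y$ has the following two properties:
\begin{itemize}
\item every ray from $y$ that shares its first $m$ steps with $\sigma$ shares its first $R$ steps with $\sigma$;
\item some ray from $x$ coalesces with $\sigma$ and avoids $\sigma_R$.
\end{itemize}
Suppose that $F_R$ occurs for infinitely many $R$. Then the same first $m$ steps serve infinitely often, and they belong to a single ray $\sigma$. By uniqueness of geodesics, only one ray from $x$ coalesces with $\sigma$. It contains $\sigma_R$ for all large $R$, which is a contradiction. Hence $\P(F_R)\to0$.

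Let $a=\min\supp\nu$. Choose $\delta>0$ so small that $4d\,\nu([0,a+2\delta])^{1/2}<1$, and put $I=[0,a+\delta]$. A union bound over paths shows that, almost surely, for large $n$, at least half of the edges of every path of $n$ steps from $y$ have time greater than $a+2\delta$.

On $E$, the sequence $d_n=T(x,\gamma_n)-T(y,\gamma_n)$ is nonincreasing and bounded, with a limit $d_\infty$. For fixed $R$, the geodesic from $x$ to $\gamma_n$ contains $\gamma_R$ for only finitely many $n$, since otherwise a ray from $x$ would coalesce with $\gamma$. For $n>R$, let $E_{R,n}$ be the part of $E$ on which
\begin{itemize}
\item $d_n-d_\infty<\delta$;
\item the geodesic from $x$ to $\gamma_n$ avoids $\gamma_R$;
\item the edge $\{\gamma_n,\gamma_{n+1}\}$ has time greater than $a+2\delta$.
\end{itemize}
On $E$, the set of $n$ for which $E_{R,n}$ occurs has lower density at least $1/2$. By Fatou's lemma,
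\begin{equation}\label{half}
\P(E)\le2\sup_{n>R}\P(E_{R,n}).
\end{equation}

On $E_{R,n}$, resample the time of $e=\{\gamma_n,\gamma_{n+1}\}$ in $I$. It decreases by more than $\delta$. Geodesics are almost surely still unique, and $\gamma$ is still a ray. For $l>n$, going through $\gamma_n$ gives
\[
T'(x,\gamma_l)<d_n+T(y,\gamma_l)-\delta<d_\infty+T(y,\gamma_l)\le T(x,\gamma_l).
\]
So the new geodesic from $x$ to $\gamma_l$ uses $e$. It therefore consists of the old geodesic from $x$ to $\gamma_n$, followed by $\gamma$. Letting $l\to\infty$, we obtain a new ray from $x$ that coalesces with $\gamma$ and avoids $\gamma_R$.

A new ray from $y$ that avoids $e$ is an old ray. One that uses $e$ shares its first $n+1$ steps with $\gamma$. Consequently the new configuration belongs to $F_R$. In it, at most $m$ edges occur as the $(n+1)$-th edge of a ray from $y$, and $e$ is one of them. Call $F_{R,n,e}$ the event described by these last two sentences. For each deterministic edge $e$, independence gives
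\[
\nu(I)\,\P\big(E_{R,n},\ \{\gamma_n,\gamma_{n+1}\}=e\big)\le\P(F_{R,n,e}).
\]
A configuration belongs to at most $m$ of the events $F_{R,n,e}$. Summing over $e$, we get $\nu(I)\P(E_{R,n})\le m\P(F_R)$. By \eqref{half}, $\P(E)\le2m\P(F_R)/\nu(I)$, and this tends to $0$ as $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ends}]
Suppose that, with positive probability, $0\in C_\infty$ and only finitely many rays start from $0$. For $H<\infty$, let $\mathcal Y$ be the set of $y\in C_\infty$ that have finitely many rays and satisfy $T(y,\tilde y)\le H$. If $H$ is large, this stationary set has positive density.

Fix $N$, and take $v_1,\dots,v_N$ and $\eps$ as in the proof of Theorem~\ref{thm:coex}. By the ergodic theorem, with probability tending to $1$ as $R\to\infty$, there are points $y_1,\dots,y_N\in\mathcal Y$ that satisfy \eqref{near}. Hence, with probability at least $1-N\eps$, there are $N$ pairwise disjoint rays starting from points of $\mathcal Y$. By Lemma~\ref{lem:attract}, every $x\in C_\infty$ then has at least $N$ rays. Letting $\eps\to0$ and then $N\to\infty$, we find that almost surely every $x\in C_\infty$ has infinitely many rays. This contradicts our assumption and proves the theorem.
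\end{proof}

\end{document}
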